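# The Hopf fibration and the resolution property of smooth algebraic stacks

Claude

*Autonomous unpublished manuscript*

## Abstract

An algebraic stack has the resolution property if each of its coherent sheaves is a quotient of a vector bundle. Totaro asked whether this holds for every smooth stack of finite type over a field with affine diagonal. We show that it does not. The obstruction has a parallel in Fischer's work on curved gauge theories, where the Hopf fibration $\mathbb S^7\to\mathbb S^4$ gives a global obstruction even though the centre-valued obstruction class vanishes. We obtain the following:

- Over every field there is a smooth five-dimensional stack with affine diagonal and generically trivial stabilizer, with a point whose stabilizer $\mathrm{SL}_2$ acts trivially on every vector bundle. No Zariski neighbourhood of this point is a quotient stack or has the resolution property. Over $\mathbb C$ the stack can be chosen with a projective good moduli space.
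- These stacks belong to a class attached to fivefolds with nodes. For quasi-projective fivefolds over an algebraically closed field of characteristic not 2, we determine exactly which of them have the resolution property: there must be a cycle of codimension two which is positive at every node.
- Over such a field, a smooth stack with affine diagonal can be a union of two open quotient stacks with the resolution property and have neither property itself.

## 1 Introduction

We study when a smooth algebraic stack is globally the quotient of a space by a linear group. The objects involved are:

- a field $k$;
- a smooth algebraic stack $\mathcal X$ of finite type over $k$ with affine diagonal;
- the vector bundles on $\mathcal X$, whose fibres are representations of the stabilizer groups.

**Definition (Resolution property and quotient stacks, [1, 2]).** A stack has the *resolution property* if every coherent sheaf on it is a quotient of a vector bundle. It is a *quotient stack* if it is isomorphic to $[Z/H]$, where $Z$ is an algebraic space and $H$ an affine group scheme of finite type over $k$.

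Totaro [1] proved that a normal noetherian stack with affine stabilizers has the resolution property if and only if it is the quotient of a quasi-affine scheme by some $\mathrm{GL}_n$. Gross [3] removed the normality assumption. In particular, the resolution property forces the diagonal to be affine, and one may ask for a converse.

**Question (Totaro, [1]).** *Does every smooth stack of finite type over a field with affine diagonal have the resolution property?*

Several theorems point towards a positive answer. Quotients of smooth separated schemes by affine algebraic groups have the resolution property [4]. A smooth Deligne–Mumford stack is a quotient stack if its generic stabilizer is trivial [2]. In characteristic zero the same holds if it is separated with quasi-projective coarse moduli space [5]. Near a point with linearly reductive stabilizer, a stack as above is a quotient étale locally [6].

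The counterexamples known to us each violate one of the hypotheses. The stack of nodal curves of genus zero with at most two nodes is smooth and not a quotient [7], but its diagonal is not affine. A $\mathbb G_m$-gerbe of infinite order over a variety has affine diagonal and is not a quotient [2], but such gerbes exist only over singular varieties.

Fischer [8, §5.1] met a parallel situation for curved Yang–Mills–Higgs gauge theories on Lie algebra bundles. Locally, a field redefinition always brings such a theory to a flat form, that of a Lie algebra action. Globally there is an invariant of all field redefinitions, a class with values in the *centre*, comparable to the class of a gerbe. Using an example of Mackenzie [9, Example 7.3.20], Fischer showed that this class is not the only obstruction. For the group $\mathrm{SU}(2)$ it vanishes, and yet no field redefinition flattens the theory on the Hopf fibration $\mathbb S^7\to\mathbb S^4$ [8, §5.1.5].

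A similar picture holds for stacks. Central obstructions are torsion on smooth varieties, so we use a semisimple stabilizer and let the Hopf fibration provide the obstruction. No theorem of [8] is needed in the proofs.

In Section 2 we explain the mechanism on a Lie groupoid and then complexify it. The cone over the Hopf fibration becomes the stack $[\mathbb A^8/\mathrm{SL}_2]$, which lies over an ordinary double point of dimension five. In Section 3 we insert this stack at the nodes of a fivefold $X$. The result is a smooth stack $\mathcal X$ with affine diagonal, the *Hopf resolution* of $X$.

Section 4 is about the obstruction. In Subsection 4.1 we attach to each node $p$ a homomorphism $\operatorname{ind}_p:\mathrm{CH}^2(U)\to\mathbb Z$, where $U$ is the smooth locus of $X$. Its value on the second Chern character of a vector bundle on $\mathcal X$ is half the sum of the squares of the weights at $p$. In Subsection 4.2 we show that there is no further obstruction.

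**Theorem (Criterion, simplified form of Thm. 4.6).** *Let $k$ be algebraically closed of characteristic not 2, and let $X$ be quasi-projective. Then $\mathcal X$ has the resolution property if and only if it is a quotient stack, and if and only if some $\alpha\in\mathrm{CH}^2(U)$ has $\operatorname{ind}_p(\alpha)>0$ at every node.*

We compute these homomorphisms for a family of hypersurfaces in Subsection 4.3, and answer the question in Subsection 4.4.

**Theorem (Counterexample, simplified form of Thm. 4.9).** *Over any field, the Hopf resolution of*
$$x_1y_1+x_2y_2=zw+z^3+w^3$$
*is a smooth stack with affine diagonal which is not a quotient stack and does not have the resolution property.*

Further ideas are borrowed as follows. Playing positivity against a relation among cycles is the method of Hironaka's non-projective threefolds [10, Appendix B]. Voisin [11] used the second Chern class to exclude locally free resolutions on general complex tori. The passage between a nodal curve and a nodal fivefold is Knörrer's periodicity [12], whose effect on the K-theory of nodal varieties is studied in [13].

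The question for stacks with finite stabilizers, and in particular for separated schemes, is not addressed here.

### 1.1 Notation and other conventions

- The field $k$ is arbitrary unless stated otherwise. A variety is an integral separated $k$-scheme of finite type. Vector bundles have finite rank.
- $G:=\mathrm{SL}_2$, and $\mathbb G_m\subset G$ is the diagonal torus.
- $\mathrm{CH}_d$ and $\mathrm{CH}^d$ are the Chow groups in dimension and codimension $d$. From [14] we use the localization sequence, homotopy invariance, pullbacks between smooth varieties and Chern classes.
- By localization, restriction of $\mathrm{CH}^2$ to an open subset is surjective. It is bijective if the complement has codimension at least 3.
- On a smooth variety, $\mathrm{ch}_2=\frac12c_1^2-c_2$ is defined for coherent sheaves and is additive in exact sequences. We have $\mathrm{ch}_2(\mathcal O_Z)=[Z]$ for a subvariety $Z$ of codimension 2.
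- If a section of a rank two bundle on a smooth variety vanishes in codimension 2, then its zero scheme represents $c_2$.
- MCM abbreviates maximal Cohen–Macaulay.

## 2 The Hopf fibration

### 2.1 A differentiable model

**Definition 2.1 (Dynkin index).** Let $R$ be a finite-dimensional representation of $G$, with weights $m_1,\dots,m_r$ under $\mathbb G_m$. We put
$$j(R):=\tfrac12\sum_i m_i^2 .$$
We use the same notation for complex representations of $\mathrm{SU}(2)$. The standard representation has $j=1$.

**Lemma 2.2 (Positivity).** *We have $j(R)\ge0$, with equality if and only if $G$ acts trivially on $R$.*

*Proof.* If $j(R)=0$, then $\mathbb G_m$ acts trivially, and so do its conjugates over $\bar k$. These are dense in the reduced scheme $G_{\bar k}$, so $G$ acts trivially. The rest is clear. ∎

The following example is not needed later, but it shows the whole mechanism.

**Example 2.3 (A single Hopf point on $\mathbb S^5$).** Let $\mathrm{SU}(2)$ act on $N_0:=\mathbb H^2$ by left multiplication. The invariant map
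$$h:\mathbb H^2\to\mathbb R^5\subset\mathbb S^5,\qquad h(a,b):=\bigl(|a|^2-|b|^2,\ 2\bar ab\bigr),$$
is a principal bundle over $\mathbb R^5\setminus\{0\}$, and over the unit sphere it is the Hopf fibration. Put $N_1:=(\mathbb S^5\setminus\{0\})\times\mathrm{SU}(2)$.

Define a Lie groupoid over $N_0\sqcup N_1$ by taking the action groupoid on $N_0$, and the fibre products $N_i\times_{\mathbb S^5}N_l$ for $(i,l)\neq(0,0)$. It is proper, its orbit space is $\mathbb S^5$, and only the origin of $N_0$ has a non-trivial isotropy group.

Let $E$ be a complex representation of this groupoid, with fibre $R$ at the origin. Away from the origin, $E$ descends to the contractible manifold $\mathbb S^5\setminus\{0\}$. On $N_0$ it is equivariantly isomorphic to $\mathbb H^2\times R$. Hence $\mathbb S^7\times_{\mathrm{SU}(2)}R$ is a trivial bundle over $\mathbb S^4$. Its second Chern number is $\pm j(R)$, so $R$ is trivial.

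**Remark.** The bundle around the origin is that of Yang's monopole [15], and the argument says that a single monopole cannot live on a closed manifold. Proper actions with too few equivariant vector bundles were found by Lück and Oliver [16], with tori as isotropy groups.

### 2.2 The algebraic model

The invariants of $\mathrm{SU}(2)$ on $\mathbb H^2$ are generated by $h$ and $|a|^2+|b|^2$, with one quadratic relation. The complexified orbit space is therefore a quadric cone.

**Definition 2.4 (The Hopf cone).** Let $V$ be the space of $2\times4$ matrices, with columns $s_1,\dots,s_4$ and with $G$ acting from the left. Put $p_{il}:=\det(s_i,s_l)$ and
$$(x_1,y_1,x_2,y_2,u,v):=(p_{12},p_{34},p_{14},p_{23},p_{13},p_{24}).$$
By the Plücker relation these functions define an invariant morphism
$$q:V\to Q:=\{x_1y_1+x_2y_2=uv\}\subset\mathbb A^6 .$$
We write $\mathcal Q:=[V/G]$, $Q^\circ:=Q\setminus\{0\}$ and $N:=q^{-1}(0)$. The standard representation defines a rank two bundle $\mathcal S$ on $\mathcal Q$, with sections $s_1,\dots,s_4$. Finally, we define subvarieties of $Q^\circ$ by
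$$\Pi_u:=\{x_1=x_2=u=0\},\qquad \Pi_v:=\{x_1=x_2=v=0\}.$$

**Lemma 2.5 (Properties of the Hopf cone).**

1. *$N$ has codimension 3 in $V$, and $\mathcal Q\to Q$ is an isomorphism over $Q^\circ$.*
2. *On $Q^\circ$ we have $\mathrm{ch}_2(\mathcal S)=-[\Pi_u]=[\Pi_v]$.*

*Proof.* (1) $N$ consists of the matrices of rank at most one, so it has dimension 5. Where $p_{12}$ is invertible, a unique element of $G$ brings a matrix to the form
$$s_1=(1,0),\qquad s_2=(0,p_{12}),\qquad s_l=(-p_{2l}/p_{12},\ p_{1l})\quad(l=3,4).$$
These formulas also define a section of $q$, so $q$ is a trivial $G$-torsor over $\{p_{12}\ne0\}$. The same holds for the other $p_{il}$.

(2) On $Q^\circ$ the $s_i$ generate $\mathcal S$, and the determinant is a perfect pairing on $\mathcal S$. So the zero scheme of $s_1$ is $\{p_{12}=p_{13}=p_{14}=0\}=\Pi_u$. Since $c_1(\mathcal S)=0$, we get $\mathrm{ch}_2(\mathcal S)=-[\Pi_u]$.

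The section $(x_1,x_2)$ of the trivial bundle has the reduced zero scheme $\Pi_u\cup\Pi_v$. Hence $[\Pi_u]+[\Pi_v]=0$. ∎

## 3 Stacks over nodal fivefolds

**Definition 3.1 (Charts).** A *chart* is an affine variety $T$ with an étale morphism $b:T\to Q$ such that $b^{-1}(0)$ is a single rational point $t$. We put
$$T^\circ:=T\setminus\{t\},\qquad W:=T\times_QV,\qquad \mathcal T:=T\times_Q\mathcal Q=[W/G].$$
The fixed point $o:=(t,0)$ of $W$ defines a closed substack $\xi\cong BG$ of $\mathcal T$.

The scheme $W$ is affine and étale over $V$, and its fibre over $t$ is $N$. By Lemma 2.5, $\mathcal T\to T$ is an isomorphism over $T^\circ$. In particular, $W$ is a smooth variety of dimension 8.

**Definition 3.2 (Marked nodal fivefolds).** A *marked nodal fivefold* consists of:

- a five-dimensional variety $X$;
- a finite set $\Sigma$ of rational points such that $U:=X\setminus\Sigma$ is smooth;
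- for each $p\in\Sigma$, a chart $(T_p,b_p)$ and an étale morphism $a_p:T_p\to X$ with $a_p(t_p)=p$ and $a_p^{-1}(\Sigma)=\{t_p\}$.

**Definition 3.3 (Hopf resolution).** The *Hopf resolution* $\mathcal X\to X$ is the following stack. An object over a scheme $B$ is a morphism $B\to X$ together with, for each $p\in\Sigma$, a lift to $\mathcal Q$ of the composition
$$B\times_XT_p\to T_p\to Q .$$
Isomorphisms are isomorphisms of the lifts. Descent holds because it holds for $\mathcal Q$.

**Proposition 3.4 (Properties of the Hopf resolution).**

1. *We have $\mathcal X\times_XU\cong U$ and $\mathcal X\times_XT_p\cong\mathcal T_p$.*
2. *$\mathcal X$ is a smooth algebraic stack of finite type and dimension 5 with affine diagonal. It contains $U$ as a dense open substack, and each $\xi_p\cong BG$ as a closed substack.*
3. *In characteristic zero, $\mathcal X\to X$ is a good moduli space.*

*Proof.* (1) Over any part of $B\times_XT_p$ lying above $U$, a lift exists and is unique up to unique isomorphism, by Lemma 2.5. This gives the first isomorphism.

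The diagonal of $T_p\times_XT_p$ is open and closed. Its complement lies above $U$, because $t_p$ is rational and is the only point above $\Sigma$. For $p'\neq p$, all of $T_p\times_XT_{p'}$ lies above $U$. So for a scheme $B$ over $T_p$, the data of Def. 3.3 reduce to one lift of $B\to T_p\to Q$. This gives the second isomorphism.

(2) The schemes $U$ and $T_p$ form an étale cover of $X$. The stacks $U$ and $[W_p/G]$ have affine diagonal, and affine morphisms descend. Hence $\mathcal X\to\mathcal X\times_X\mathcal X$ is affine. Since $X$ is separated, the absolute diagonal is affine too.

The morphism $U\sqcup\bigsqcup_pW_p\to\mathcal X$ is a smooth atlas with smooth source of finite type. The open substack $U$ is dense because $N$ is nowhere dense in $W_p$. By (1), the fibre of $\mathcal X$ over $p$ is $[N/G]$, in which $\xi_p$ is closed.

(3) Classical invariant theory gives $k[V]^G=k[Q]$, so $\mathcal Q\to Q$ is a good moduli space. This property is stable under base change and étale local on the target [17]. ∎

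**Lemma 3.5 (Gluing vector bundles).** *Let $E_U$ be a vector bundle on $U$, and let $E_p$ be vector bundles on the $\mathcal T_p$ with isomorphisms $E_p|_{T_p^\circ}\cong a_p^*E_U$. Then they are the pullbacks of one vector bundle on $\mathcal X$. The same holds after replacing each $T_p$ by an affine open neighbourhood of $t_p$.*

*Proof.* We define a descent datum for the étale cover of $\mathcal X$ by $U$ and the $\mathcal T_p$. On the diagonal parts of the double overlaps we take the identity. All other parts lie above $U$, and there we use the given identifications with $E_U$. The cocycle condition holds above $U$ by construction. It then holds everywhere, because the triple overlaps are reduced and their parts above $U$ are dense. ∎

## 4 Obstruction for the resolution property

### 4.1 The instanton number at a node

We need an algebraic version of integration over $\mathbb S^4$. It is a restriction map in equivariant intersection theory [18], which we write out in terms of ordinary Chow groups.

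For a chart $T$ let
$$Y:=\bigl(W\times(\mathbb A^3\setminus\{0\})\bigr)/\mathbb G_m ,$$
where $\mathbb G_m\subset G$ acts on the second factor by scaling. This is a Zariski locally trivial bundle over $\mathbb P^2$ with fibre $W$, so it is a smooth variety. The fixed point $o$ gives a section $\sigma:\mathbb P^2\to Y$.

There is a natural morphism $\pi:Y\to\mathcal T$, and we put $Y^\circ:=\pi^{-1}(T^\circ)$. By Lemma 2.5, the complement of $Y^\circ$ has codimension 3.

**Definition 4.1 (Instanton number).** The *instanton number* of a chart is the composition
$$\operatorname{ind}:\ \mathrm{CH}^2(T^\circ)\xrightarrow{\ \pi^*\ }\mathrm{CH}^2(Y^\circ)\cong\mathrm{CH}^2(Y)\xrightarrow{\ \sigma^*\ }\mathrm{CH}^2(\mathbb P^2)=\mathbb Z .$$
For a marked nodal fivefold and $p\in\Sigma$ we put
$$\operatorname{ind}_p:=\operatorname{ind}\circ\, a_p^*:\ \mathrm{CH}^2(U)\to\mathbb Z .$$
Both maps are extended to rational coefficients.

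**Proposition 4.2 (The instanton number is the Dynkin index).** *Let $\mathcal T'\subset\mathcal T$ be an open substack containing $\xi$, and let $E$ be a vector bundle on $\mathcal T'$. If $\alpha\in\mathrm{CH}^2(T^\circ)_{\mathbb Q}$ agrees with $\mathrm{ch}_2(E)$ on $T^\circ\cap\mathcal T'$, then*
$$\operatorname{ind}(\alpha)=j(E|_\xi).$$

**Remark 4.3.** We will use three special cases.

- For $E=0$: a class which vanishes on a punctured Zariski neighbourhood of $t$ has instanton number zero.
- For $E$ pulled back from $T$: we have $\operatorname{ind}(\mathrm{ch}_2(E))=0$.
- For $E=\mathcal S$: by Lemma 2.5,
$$\operatorname{ind}(b^*[\Pi_u])=-1,\qquad \operatorname{ind}(b^*[\Pi_v])=1. \tag{4.1}$$

*Proof of Prop. 4.2.* The open set $Y':=\pi^{-1}(\mathcal T')$ contains $\sigma(\mathbb P^2)$. Let $\beta\in\mathrm{CH}^2(Y)_{\mathbb Q}$ be the extension of $\pi^*\alpha$. The classes $\beta|_{Y'}$ and $\mathrm{ch}_2(\pi^*E)$ agree on $Y'\cap Y^\circ$. The complement of this set in $Y'$ has codimension 3, so they agree on $Y'$.

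The morphism $\pi\circ\sigma$ factors through $B\mathbb G_m\to BG=\xi$ and classifies the torsor $\mathbb A^3\setminus\{0\}\to\mathbb P^2$. Thus $\sigma^*\pi^*E\cong\bigoplus_i\mathcal O(\pm m_i)$, where the $m_i$ are the weights of $E|_\xi$. Therefore $\sigma^*\beta$ has degree $\frac12\sum_im_i^2$. ∎

**Theorem 4.4 (The obstruction).** *Let $\mathcal X$ be the Hopf resolution of a marked nodal fivefold.*

1. *If $\mathcal X$ has the resolution property or is a quotient stack, then there is an $\alpha\in\mathrm{CH}^2(U)$ with $\operatorname{ind}_p(\alpha)>0$ for all $p\in\Sigma$.*
2. *Suppose that $\operatorname{ind}_p=0$, and let $\mathcal X'\subset\mathcal X$ be an open substack containing $\xi_p$. Then $G$ acts trivially on $E|_{\xi_p}$ for every vector bundle $E$ on $\mathcal X'$. Moreover, $\mathcal X'$ is not a quotient stack and does not have the resolution property.*

*Proof.* We first show that either property, for an open substack containing $\xi_p$, yields a vector bundle $E$ on it with $E|_{\xi_p}$ non-trivial.

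With the resolution property, choose a surjection from a vector bundle $E$ onto the standard representation, viewed as a coherent sheaf supported on $\xi_p$. Then $E|_{\xi_p}$ surjects onto $k^2$. For a quotient stack $[Z/H]$, a faithful representation of $H$ gives a vector bundle on which all stabilizers act faithfully.

(1) Let $E$ be the direct sum of such bundles over all $p\in\Sigma$, and put $\alpha:=(c_1^2-2c_2)(E|_U)$. By Prop. 4.2 and Lemma 2.2,
$$\operatorname{ind}_p(\alpha)=2j(E|_{\xi_p})>0 .$$

(2) Given $E$, extend $\mathrm{ch}_2(E|_{U\cap\mathcal X'})$ to a class $\alpha$ on $U$. By Prop. 4.2 we have $j(E|_{\xi_p})=\operatorname{ind}_p(\alpha)=0$. So $E|_{\xi_p}$ is trivial by Lemma 2.2. By the first step, $\mathcal X'$ has neither property. ∎

### 4.2 Completeness of the obstruction

In this subsection $k$ is algebraically closed of characteristic not 2. We use the following results.

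- **[19]** Let $\Phi,\Psi$ be square matrices over a polynomial ring with $\Phi\Psi=\Psi\Phi=f\cdot1$, where $f$ is non-constant. On $\{f=0\}$, the 2-periodic complex defined by $\Phi$ and $\Psi$ is exact, and the images of both matrices are MCM.
- **[12]** The ring $\widehat{\mathcal O}_{Q,0}$ has exactly two non-free indecomposable MCM modules, each minimally generated by four elements. They arise from the two branches of $uv=0$ by applying Knörrer periodicity twice.
- **[20, Chapter 1]** Finitely generated modules over a noetherian local ring are isomorphic if their completions are.
- **[21]** The quotient of $\mathrm{GL}_r$ by a closed reductive subgroup is affine.

Let $\Phi:=(p_{il})$ be the generic skew $4\times4$ matrix and $\Psi$ its Pfaffian adjugate. Their product is the equation of $Q$ times the identity. So $S_+:=\operatorname{im}\Phi$ and $S_-:=\operatorname{im}\Psi$ are MCM sheaves on $Q$, with exact sequences
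$$0\to S_-\to\mathcal O_Q^4\to S_+\to0,\qquad 0\to S_+\to\mathcal O_Q^4\to S_-\to0 . \tag{4.2}$$

For a coherent sheaf $F$ on a chart we write $\operatorname{ind}(F):=\operatorname{ind}(\mathrm{ch}_2(F|_{T^\circ}))$, and we define $\operatorname{ind}_p(F)$ for sheaves on $X$ in the same way. This number is additive in exact sequences. By Remark 4.3 it depends only on the stalk at the node, and it vanishes for vector bundles.

**Lemma 4.5 (MCM sheaves at a node, variant of [12]).** *Let $M$ be an MCM sheaf on a chart $T$. On a Zariski neighbourhood of $t$ we have*
$$M\cong b^*\bigl(S_+^{\,d}\oplus S_-^{\,e}\oplus\mathcal O_Q^{\,c}\bigr),\qquad\text{with}\quad \operatorname{ind}(M)=d-e .$$

*Proof.* On $Q^\circ$ the matrix $\Phi$ is the composition of the surjection $\mathcal O^4\to\mathcal S$, the isomorphism $\mathcal S\cong\mathcal S^*$, and the dual injection $\mathcal S^*\to\mathcal O^4$. So $S_+\cong\mathcal S$ there. Prop. 4.2 and (4.2) give $\operatorname{ind}(b^*S_\pm)=\pm1$.

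At the origin, $S_\pm$ has rank 2 and needs four generators, because the entries of $\Phi$ and $\Psi$ vanish there. Its completion is not free, so it contains one of the two indecomposable modules as a summand. By counting generators, it equals that module.

The completions of $S_+$ and $S_-$ are not isomorphic, since otherwise the stalks would be isomorphic and the instanton numbers would agree. So they are the two indecomposable modules. The claimed decomposition therefore holds for the completion of $M_t$. It then holds for $M_t$, and hence near $t$. ∎

**Theorem 4.6 (Criterion for the resolution property).** *Let $k$ be algebraically closed of characteristic not 2, and let $X$ be a quasi-projective marked nodal fivefold. The following are equivalent:*

1. *$\mathcal X$ has the resolution property.*
2. *$\mathcal X$ is a quotient stack.*
3. *There is an $\alpha\in\mathrm{CH}^2(U)$ with $\operatorname{ind}_p(\alpha)>0$ for all $p\in\Sigma$.*

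**Remark.** A small resolution of a projective nodal threefold is projective exactly when some divisor is positive on all exceptional curves. Condition (3) is an analogue in codimension two.

*Proof of Thm. 4.6.* By Thm. 4.4 it remains to show that (3) implies (1) and (2). We may assume $\Sigma\neq\emptyset$. Put $n_p:=\operatorname{ind}_p(\alpha)>0$.

*Step 1: an MCM sheaf with the right instanton numbers.* Write $\alpha$ as a difference of two effective cycles. Let $F_+$ and $F_-$ be the corresponding direct sums of structure sheaves of subvarieties of $X$, so that
$$\operatorname{ind}_p(F_+)-\operatorname{ind}_p(F_-)=n_p .$$
Since $X$ is quasi-projective, both sheaves have resolutions by vector bundles. Let $M$ be the direct sum of a sixth syzygy of $F_+$ and a fifth syzygy of $F_-$. The variety $X$ is Cohen–Macaulay of dimension 5, so $M$ is MCM, and in particular locally free on $U$. By additivity, $\operatorname{ind}_p(M)=n_p$.

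*Step 2: removing $S_-$ locally.* The chart at $p$ identifies $\widehat{\mathcal O}_{X,p}$ with $\widehat{\mathcal O}:=\widehat{\mathcal O}_{Q,0}$. By Lemma 4.5,
$$\widehat M_p\cong\widehat S_+^{\,n_p+e}\oplus\widehat S_-^{\,e}\oplus\widehat{\mathcal O}^{\,c}$$
for some $e,c$ depending on $p$. Take the direct sum of $e$ copies of each completed sequence (4.2), and of the split extension of $\widehat S_+^{\,n_p}\oplus\widehat{\mathcal O}^{\,c}$ by itself. This gives
$$0\to\widehat M_p\to\widehat S_+^{\,2n_p}\oplus\widehat{\mathcal O}^{\,8e+2c}\to\widehat M_p\to0 . \tag{4.3}$$

*Step 3: globalizing the extension.* Choose an ample line bundle $L$ with a section $\ell$ such that $X_\ell:=\{\ell\ne0\}$ is affine and contains $\Sigma$. The module $\operatorname{Ext}^1_{X_\ell}(M,M)$ has finite length and is supported on $\Sigma$. Hence
$$\operatorname{Ext}^1_{X_\ell}(M,M)=\bigoplus_{p\in\Sigma}\operatorname{Ext}^1(\widehat M_p,\widehat M_p),$$
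and the extensions (4.3) define one class on $X_\ell$.

Choose an exact sequence $0\to K\to P\to M\to0$ on $X$ with $P$ a vector bundle. The class comes from a homomorphism $\varphi:K|_{X_\ell}\to M|_{X_\ell}$. For large $n$, the map $\ell^n\varphi$ extends to $K\to M\otimes L^n$ on $X$. The pushout is an exact sequence
$$0\to M\otimes L^n\to M'\to M\to0 .$$
The sheaf $M'$ is locally free on $U$, and its completion at $p$ is the middle term of (4.3).

*Step 4: passing to the stack.* After shrinking $T_p$, the sheaf $a_p^*M'$ is the direct sum of $b_p^*S_+^{\,2n_p}$ and a trivial bundle. Recall that $S_+\cong\mathcal S$ on $Q^\circ$. By Lemma 3.5, $M'|_U$ extends to a vector bundle $E$ on $\mathcal X$ whose pullback to $\mathcal T_p$ is the direct sum of $\mathcal S^{2n_p}$ and a trivial bundle.

Let $r$ be the rank of $E$ and $Z$ its frame bundle. Over $U$, the morphism $Z\to X$ is affine. Over $T_p$ we have
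$$Z\times_XT_p=W_p\times^G\mathrm{GL}_r ,$$
where $G\to\mathrm{GL}_r$ is a closed embedding because $n_p>0$. This space is affine over the affine variety $\mathrm{GL}_r/G$, so it is an affine scheme. By descent, $Z$ is a scheme affine over $X$. Thus $\mathcal X=[Z/\mathrm{GL}_r]$, which proves (2).

The pullback of $L$ to $Z$ is ample and equivariant. For an equivariant coherent sheaf $F$ on $Z$, some $F\otimes L^m$ is generated by finitely many global sections. These lie in a finite-dimensional subrepresentation $R$ of $H^0(Z,F\otimes L^m)$. Then $R\otimes L^{-m}\to F$ is an equivariant surjection, which proves (1). ∎

### 4.3 Fivefolds attached to plane curves

The field $k$ is arbitrary again. Let $g\in k[z,w]$ be non-constant and squarefree. Assume that the curve $\Gamma:=\{g=0\}$ is smooth apart from *split nodes*. These are rational points at which, in suitable affine coordinates, $g$ equals $zw$ plus terms of higher order. Put
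$$X_g:=\{x_1y_1+x_2y_2=g(z,w)\}\subset\mathbb A^6 .$$
This is a variety, and its non-smooth points are the nodes of $\Gamma$, placed at $x_1=y_1=x_2=y_2=0$.

We construct a chart at a node. In coordinates as above, write
$$g=Az^2+Bzw+Cw^2,\qquad A(0)=C(0)=0,\quad B(0)=1 .$$
The surface $\{s^2-Bs+AC=0\}$ is étale over the $(z,w)$-plane at the point $(z,w,s)=(0,0,1)$. Near this point,
$$g=uv,\qquad u:=sz+Cw,\quad v:=w+Az/s ,$$
and $u,v$ have the linear parts $z,w$. Choose an affine open neighbourhood $D$ of the point such that:

- $D$ is irreducible, and both $(z,w)$ and $(u,v)$ are étale on $D$;
- the point is the only one above a node, and the only common zero of $u$ and $v$;
- the curves $\{u=0\}$ and $\{v=0\}$ in $D$ are irreducible.

Then $T:=\{x_1y_1+x_2y_2=uv\}\subset\mathbb A^4\times D$ is étale over both $X_g$ and $Q$. Doing this at every node makes $X_g$ a marked nodal fivefold. At each node we are free to interchange $u$ and $v$.

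**Definition 4.7 (Directed dual graph).** The vertices of the *directed dual graph* are the irreducible components $\Gamma_i$ of $\Gamma$. Each node $p$ is an edge, from the component $\operatorname{tail}(p)$ containing the branch $u=0$ to the component $\operatorname{head}(p)$ containing the branch $v=0$.

**Proposition 4.8 (Instanton numbers of $X_g$).** *The group $\mathrm{CH}^2(U)$ is generated by the classes of $Z_i:=\{x_1=x_2=0,\ (z,w)\in\Gamma_i\}$, and*
$$\operatorname{ind}_p\Bigl(\sum_ir_i[Z_i]\Bigr)=r_{\operatorname{head}(p)}-r_{\operatorname{tail}(p)} . \tag{4.4}$$

*Proof.* We have $\mathrm{CH}^2(U)=\mathrm{CH}_3(X_g)$. Solving the equation for $y_1$ and for $y_2$, respectively, gives
$$X_g\cap\{x_1\neq0\}\cong\mathbb G_m\times\mathbb A^4,\qquad X_g\cap\{x_1=0,\ x_2\ne0\}\cong\mathbb G_m\times\mathbb A^3 .$$
Both are open in affine spaces of dimension greater than 3, so both have $\mathrm{CH}_3=0$. The rest of $X_g$ is $\mathbb A^2\times\Gamma=\bigcup_iZ_i$, which has dimension 3. By localization, the $[Z_i]$ generate.

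The preimage of $\Gamma_i$ in $D$ is the reduced union of those among $\{u=0\}$ and $\{v=0\}$ which map to $\Gamma_i$. Therefore
$$a_p^*\sum_ir_i[Z_i]=r_{\operatorname{tail}(p)}\,b_p^*[\Pi_u]+r_{\operatorname{head}(p)}\,b_p^*[\Pi_v],$$
and (4.4) follows from (4.1). ∎

### 4.4 Results

**Theorem 4.9 (A smooth stack with affine diagonal without the resolution property).** *Let $k$ be any field, and let $\mathcal X$ be the Hopf resolution of*
$$X=\{x_1y_1+x_2y_2=zw+z^3+w^3\}\subset\mathbb A^6 .$$
*Then $\mathcal X$ is smooth of finite type, has affine diagonal, and contains a dense open scheme. No open substack containing the point $\xi\cong B\mathrm{SL}_2$ is a quotient stack or has the resolution property.*

**Remark.** The tangent complex of $\mathcal X$ restricts to $\xi$ with class $V-\mathfrak{sl}_2$, and $j(V)=4=j(\mathfrak{sl}_2)$. This equality makes it possible for $\operatorname{ind}_p$ to vanish on $\mathrm{ch}_2$ of the tangent bundle of $U$, and it explains the choice of four columns in Def. 2.4.

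*Proof of Thm. 4.9.* Let $g:=zw+z^3+w^3$. Since $3g-z\partial_zg-w\partial_wg=zw$, a non-smooth point of $\Gamma$ satisfies $zw=0=z^3+w^3$. So the origin is the only one, and it is a split node.

The polynomial $g$ is irreducible, being the sum of two coprime forms of consecutive degrees. Hence the directed dual graph is a single loop, and $\operatorname{ind}_p=0$ by (4.4). Now apply Prop. 3.4 and Thm. 4.4(2). ∎

The failure is already visible in the Grothendieck groups.

**Corollary 4.10 (Vector bundles do not generate K-theory).** *For the stack of Thm. 4.9, the map from the Grothendieck group of vector bundles to that of coherent sheaves has a cokernel of infinite rank.*

*Proof.* For a coherent sheaf $F$ on $\mathcal X$ with pullback $F_W$ to $W$, let
$$\chi(F):=\sum_i(-1)^i\operatorname{char}_{\mathbb G_m}\operatorname{Tor}_i^{\mathcal O_W}\bigl(F_W,k(o)\bigr)\in\mathbb Z[\tau,\tau^{-1}] .$$
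The sum is finite because $W$ is smooth, and $\chi$ is additive. By Thm. 4.4(2) it is a constant for every vector bundle. For a representation $R$, viewed as a sheaf supported on $\xi$, the Koszul resolution gives
$$\chi(R)=\operatorname{char}(R)\,(1-\tau)^4(1-\tau^{-1})^4 .$$
These elements span a subgroup of infinite rank. ∎

The next result shows that the obstruction can also be purely global.

**Theorem 4.11 (Directed cycles as obstruction).** *Let $k$ be algebraically closed of characteristic not 2, and let $\mathcal X$ be the Hopf resolution of $X_g$.*

1. *$\mathcal X$ has the resolution property, or equivalently is a quotient stack, if and only if the directed dual graph has no directed cycle.*
2. *$\mathcal X$ has these properties Zariski locally if and only if the graph has no loop.*

*Proof.* (1) There are integers $r_i$ which increase strictly along every edge if and only if there is no directed cycle. So the claim follows from Thm. 4.6 and Prop. 4.8.

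(2) If $p$ is a loop, then $\operatorname{ind}_p=0$ and Thm. 4.4(2) applies. Otherwise $\operatorname{ind}_p[Z_{\operatorname{head}(p)}]=1$, and Thm. 4.6 applies to the complement of the other nodes in $X_g$. ∎

**Example 4.12 (Locally but not globally a quotient).** Keep $k$ as in Thm. 4.11 and let $g=w(w-z^2+z)$. The curve consists of a line and a conic meeting in two nodes. If both edges have the same direction, then $\mathcal X$ has the resolution property. If they have opposite directions, then $\mathcal X$ is a union of two open quotient stacks with the resolution property, but has neither property itself.

Finally, a projective moduli space does not help. So the theorem of Kresch and Vistoli [5] does not extend from coarse to good moduli spaces.

**Theorem 4.13 (An example with projective good moduli space).** *Let $k=\mathbb C$ and $f_2:=x_1y_1+x_2y_2-uv$. Let $f_3$ be a cubic form in the same variables such that the scheme $F:=\{f_2=f_3=0\}\subset\mathbb P^5$ is a smooth threefold. Then the cubic*
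$$X:=\{x_0f_2+f_3=0\}\subset\mathbb P^6$$
*is the good moduli space of a smooth stack with affine diagonal and generically trivial stabilizer which is not a quotient stack and does not have the resolution property, even Zariski locally.*

*Proof.* At a singular point of $X$ we have $f_2=f_3=0$ and $x_0\,\mathrm df_2+\mathrm df_3=0$. Since $F$ is smooth, the only such point is $p=[1:0:\dots:0]$. By the formal Morse lemma and Artin approximation, $(X,p)$ and $(Q,0)$ have a common étale neighbourhood. After shrinking, this is a chart as in Def. 3.2. By Prop. 3.4 and Thm. 4.4(2), it suffices to show that $\operatorname{ind}_p=0$.

Projection from $p$ identifies $X\setminus\{f_2=0\}$ with the complement of a quadric in $\mathbb P^5$. Its group $\mathrm{CH}_3$ is killed by 2, because the quadric contains a threefold of degree 2.

The remaining part $C:=X\cap\{f_2=0\}$ is the projective cone over $F$, and $C\setminus\{p\}$ is a line bundle over $F$. Hence $\mathrm{CH}_3(C)\cong\operatorname{Pic}(F)$. By the Lefschetz theorem this group is generated by a hyperplane section, which we can take to be $C\cap\{x_0=0\}$.

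By localization, twice any class in $\mathrm{CH}_3(X)=\mathrm{CH}^2(U)$ is a multiple of $[C\cap\{x_0=0\}]$. This subvariety does not contain $p$, so $\operatorname{ind}_p=0$ by Remark 4.3. ∎

## 5 Future works

The argument needs a stabilizer of positive dimension, since Chern classes of representations of finite groups are torsion. It therefore says nothing about smooth separated Deligne–Mumford stacks or algebraic spaces.

It also uses that $\mathrm{SL}_2$ is not abelian. For a torus the adjoint representation is trivial, so the cancellation described after Thm. 4.9 cannot occur. One may ask whether a smooth stack with affine diagonal, diagonalizable stabilizers and a quasi-projective good moduli space always has the resolution property.

Finally, Thm. 4.6 suggests looking for a similar criterion for general reductive stabilizers. The positive integer at a node would be replaced by a positive definite invariant quadratic form on the Lie algebra of each stabilizer.

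## List of References

[1] B. Totaro, *The resolution property for schemes and stacks*, J. Reine Angew. Math. 577 (2004), 1–22.

[2] D. Edidin, B. Hassett, A. Kresch, A. Vistoli, *Brauer groups and quotient stacks*, Amer. J. Math. 123 (2001), 761–777.

[3] P. Gross, *Tensor generators on schemes and stacks*, Algebr. Geom. 4 (2017), 501–522.

[4] R. W. Thomason, *Equivariant resolution, linearization, and Hilbert's fourteenth problem over arbitrary base schemes*, Adv. Math. 65 (1987), 16–34.

[5] A. Kresch, A. Vistoli, *On coverings of Deligne–Mumford stacks and surjectivity of the Brauer map*, Bull. London Math. Soc. 36 (2004), 188–192.

[6] J. Alper, J. Hall, D. Rydh, *A Luna étale slice theorem for algebraic stacks*, Ann. of Math. 191 (2020), 675–738.

[7] A. Kresch, *Flattening stratification and the stack of partial stabilizations of prestable curves*, Bull. London Math. Soc. 45 (2013), 93–102.

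[8] S.-R. Fischer, *Geometry of curved Yang-Mills-Higgs gauge theories*, Ph.D. thesis, Geneva and Lyon, 2021.

[9] K. C. H. Mackenzie, *General Theory of Lie Groupoids and Lie Algebroids*, Cambridge University Press, 2005.

[10] R. Hartshorne, *Algebraic Geometry*, Springer, 1977.

[11] C. Voisin, *A counterexample to the Hodge conjecture extended to Kähler varieties*, Int. Math. Res. Not. (2002), 1057–1075.

[12] H. Knörrer, *Cohen–Macaulay modules on hypersurface singularities I*, Invent. Math. 88 (1987), 153–164.

[13] M. Kalck, N. Pavic, E. Shinder, *Obstructions to semiorthogonal decompositions for singular threefolds I: K-theory*, Mosc. Math. J. 21 (2021), 567–592.

[14] W. Fulton, *Intersection Theory*, 2nd ed., Springer, 1998.

[15] C. N. Yang, *Generalization of Dirac's monopole to $\mathrm{SU}_2$ gauge fields*, J. Math. Phys. 19 (1978), 320–328.

[16] W. Lück, B. Oliver, *The completion theorem in K-theory for proper actions of a discrete group*, Topology 40 (2001), 585–616.

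[17] J. Alper, *Good moduli spaces for Artin stacks*, Ann. Inst. Fourier 63 (2013), 2349–2402.

[18] D. Edidin, W. Graham, *Equivariant intersection theory*, Invent. Math. 131 (1998), 595–634.

[19] D. Eisenbud, *Homological algebra on a complete intersection, with an application to group representations*, Trans. Amer. Math. Soc. 260 (1980), 35–64.

[20] G. J. Leuschke, R. Wiegand, *Cohen–Macaulay Representations*, American Mathematical Society, 2012.

[21] R. W. Richardson, *Affine coset spaces of reductive algebraic groups*, Bull. London Math. Soc. 9 (1977), 38–41.
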